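\documentclass[11pt,leqno]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\spec}{Spec}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\renewcommand{\AA}{\mathbb A}
\newcommand{\GG}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fc}{\mathfrak c}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
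\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{thm}

\title{Acyclic critical charts and the Donaldson--Thomas motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that motives of vanishing cycles glue to a Voevodsky motive with
$\ZZ[1/2]$-coefficients on every oriented d-critical stack with the resolution
property, and on the stack of coherent sheaves on a projective Calabi--Yau
threefold. In this setting, this proves a conjecture of Kontsevich and Soibelman.
The proof rests on a global Darboux theorem: a d-critical stack with the
resolution property has a smooth cover by a single affine critical locus whose
fibres are motivically acyclic in any prescribed range of weights.
\end{abstract}

\maketitle

\tableofcontents

\subsection*{Introduction}

Donaldson--Thomas invariants are virtual counts of stable sheaves on a
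Calabi--Yau threefold (\cite{Tho00}). Behrend showed in \cite{Beh09} that they
are Euler characteristics, weighted by a constructible function which on a
critical locus counts vanishing cycles. The moduli spaces in question are indeed
critical loci locally (\cite{PTVV13}, \cite{BBBJ15}), and Joyce's
\emph{d-critical structures} record how these local descriptions fit together
(\cite{Joy15}). The refined theory of Kontsevich and Soibelman (\cite{KS10},
\cite{KS11}) asks for motives in place of numbers. It leads to the following
\emph{gluing conjecture} (see \cite[Sect.~1.2]{HHR24}): given suitable orientation
data, the motives of vanishing cycles attached by Ayoub \cite{Ayo07} to the local
charts are the restrictions of one motivic sheaf on the moduli space.

Several of the expected invariants of this motive have been constructed directly.
There is a perverse sheaf $P_X$, which underlies a mixed Hodge module
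(\cite{BBDJS15}, \cite{KL12}; \cite{BBBJ15} for stacks) and a perverse Nori
motive (see \cite{Des25}). There is also a class in a Grothendieck ring of
varieties (\cite{BJM19}). The motive itself is needed if one wants to speak of
algebraic cycles with coefficients in $P_X$.

These constructions do not carry over to \emph{triangulated motives}. Perverse
objects have no negative extensions, so that a cocycle condition on triple
overlaps is enough to glue them. For Voevodsky motives this vanishing is an open
problem of Beilinson--Soul\'e type, and one faces infinitely many coherence
conditions. The closest work to ours is that of Hennion, Holstein and Robalo. They
proved a contractibility theorem for the stack of local charts, designed to
address such conditions for both motives and matrix factorizations
(\cite{HHR24}), and they applied it to glue categories of matrix factorizations
up to isotopy (\cite{HHR25}). To our knowledge, the gluing of motives has remained
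open, even with rational coefficients.

\bigskip

Here we prove the gluing conjecture for Voevodsky motives with coefficients in
$\Lambda=\ZZ[1/2]$, on stacks with the resolution property. The only orientation
datum required is the usual square root of the canonical bundle. More precisely,
on such an oriented d-critical stack $X$ we construct a constructible motive
$\varphi_X$ with the following property. Let $f$ be a function on a smooth affine
scheme $U$, and let $p:\Crit(f)\to X$ be a smooth morphism compatible with the
d-critical structures, such that $n=\dim U-\dim p$ is even. Then
$$
p^*\varphi_X\simeq \Phi_f(\Lambda)|_{\Crit(f)}\otimes\chi\,(n/2)[n],
$$
where $\Phi_f$ denotes motivic vanishing cycles and $\chi$ is the rank one Artin
motive given by the orientation. This property determines $\varphi_X$ up to
isomorphism: see Theorem~\ref{thm:main}. Over $\CC$, the Betti realization of
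$\varphi_X$ is $P_X$ (Corollary~\ref{cor:betti}).

We avoid the coherence conditions by using a single chart. One cannot expect $X$
to be a critical locus globally; for an obstruction lying in a Witt group, see
\cite{BG13}. We show however that for every $m$ there is a chart as above for
which $p$ induces isomorphisms on motivic cohomology in weights less than $m$,
universally (Theorem~\ref{thm:darboux}). The main point is that the
nondegenerate quadratic corrections to a potential can be parametrized by
approximations of the space $\Sp/\mathrm O$, which is acyclic away from $2$. The
motive $\varphi_X$ is then the part of low weight of the direct image under
$p_\sharp$ of the vanishing cycles of this chart.

Approximation by highly acyclic varieties goes back to Totaro \cite{Tot99} and
Edidin and Graham \cite{EG98}, and our truncation is a variant of Voevodsky's
slice filtration (see \cite{HK06}). To compare two charts we make global, over an
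affine base, the local arguments of \cite[Sect.~2.3]{Joy15}.

One consequence is that the Donaldson--Thomas cohomology of a projective moduli
space of stable sheaves is the realization of a geometric motive, and receives a
cycle class map from a motivic cohomology theory (Corollary~\ref{cor:CY}). We do
not treat integral or spherical coefficients, nor arbitrary Artin stacks; see
Remark~\ref{rem:final}.

\subsection*{Organization of the paper}
Section 1 collects what we need about weights in motivic cohomology, quadric
bundles and vanishing cycles. Section 2 compares charts and constructs the acyclic
ones. Section 3 contains the gluing theorem and its applications.

\subsection*{Conventions}
We fix an algebraically closed field $k$ of characteristic $0$ and put
$\Lambda=\ZZ[1/2]$. Schemes are quasi-projective over $k$, unless another base
field is indicated. Except in Corollary~\ref{cor:CY}, a \emph{stack} is a quotient
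$[Z/\GL_N]$ with $Z$ quasi-affine of finite type. By \cite{Tot04} and
\cite{Gro17}, these are exactly the Artin stacks of finite type with affine
stabilizers which have the resolution property. They have affine diagonal. They
include quasi-projective schemes and their quotients by linearized actions of
affine algebraic groups. A \emph{quadratic bundle} is a vector bundle with a
nondegenerate quadratic form with values in $\cO$.

\section{Basics on weights and vanishing cycles}

\begin{num}
For a scheme $S$, let $\DM(S)$ be the stable $\infty$-category of modules over the
motivic Eilenberg--MacLane spectrum with coefficients in $\Lambda$ (see
\cite{CD15}). Its unit is again denoted by $\Lambda$. If $t$ is a smooth morphism,
$t_\sharp$ is the left adjoint of $t^*$. The \emph{constructible} objects form the
thick subcategory generated by the $t_\sharp\Lambda(j)$, $j\in\ZZ$. We use the
following facts.
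\begin{itemize}
\item[(M1)] $\DM$ satisfies Zariski descent and has the six operations. For $Y$
smooth over $k$, the group $\Hom_{\DM(Y)}(\Lambda,\Lambda(j)[i])$ is the motivic
cohomology $H^{i,j}(Y)$ with coefficients in $\Lambda$. It vanishes when the
weight $j$ is negative.
\item[(M2)] (\cite[Prop.~7.2]{CD15}) Constructible objects of $\DM(S)$ lie in the
thick subcategory generated by the $g_*\Lambda(j)$, where $j\in\ZZ$, the morphism
$g:Y\to S$ is projective, and $Y$ is smooth over $k$.
\item[(M3)] A constructible object is zero if its pullbacks to all residue fields
are zero (\cite[Prop.~4.3.17]{CD19}; see also \cite[Lem.~2.4]{DFJK19}). Over a
field, pullback along an extension whose degree is a power of $2$ is faithful, by
transfer.
\end{itemize}
\end{num}

\begin{df}
Let $m$ be an integer. We write $\DM_{\geq m}(S)$ for the thick subcategory of
objects $C$ such that
$$
\RHom(g^*C,\Lambda(j))=0
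$$
for all $j<m$ and all morphisms $g:Y\to S$ with $Y$ smooth over $k$. We write
$\DM_{<m}(S)$ for its right orthogonal.
\end{df}

\begin{lm}\label{lm:weights}
\begin{enumerate}
\item The categories $\DM_{\geq m}$ are stable under all pullbacks and under
$t_\sharp$ for $t$ smooth. The categories $\DM_{<m}$ are stable under smooth
pullbacks. Membership in either is Zariski local.
\item Let $N\in\DM(S)$ be constructible. Then $N\in\DM_{<m}(S)$ for $m$ large.
Moreover there is $a\geq0$ such that, for all $m$ and all $u:S'\to S$,
$$
u^*N\otimes\DM_{\geq m+a}(S')\subset\DM_{\geq m}(S').
$$
\end{enumerate}
\end{lm}

\begin{proof}
(1) Stability of $\DM_{\geq m}$ under pullbacks is clear. Stability under
$t_\sharp$ follows from base change and adjunction, since a smooth $Y$-scheme is
smooth over $k$. By adjunction, $t^*$ then preserves $\DM_{<m}$. Locality follows
from Mayer--Vietoris.

(2) For $g:Y\to S$ with $Y$ smooth over $k$ and $j<m$, the object $g_*\Lambda(j)$
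lies in $\DM_{<m}(S)$ by definition. So the first claim follows from (M2). For the
second we may assume $N=t_\sharp\Lambda(j)$. Then
$u^*N\otimes C=t'_\sharp t'^*C(j)$, where $t'$ is the base change of $t$, and any
$a\geq-j$ works by (1).
\end{proof}

\begin{df}
Let $p:J\to S$ be a smooth quasi-projective morphism of schemes or stacks. We say
that $p$ is \emph{$m$-acyclic} if, for every $Y\to S$ with $Y$ a smooth
$k$-scheme, the map $H^{i,j}(Y)\to H^{i,j}(Y\times_SJ)$ is bijective for all $i$
and all $j<m$.
\end{df}

Such morphisms are stable under composition and base change. If $S$ is a scheme,
the condition says that the fibre of $p_\sharp\Lambda\to\Lambda$ lies in
$\DM_{\geq m}(S)$. A torsor under a vector bundle is $m$-acyclic for all $m$. By
purity and (M1), an $m$-acyclic morphism remains so after removing from $J$ a
closed subset of codimension at least $m$ in every fibre.

\begin{lm}\label{lm:fibres}
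Suppose that for every finitely generated extension $\kappa$ of $k$ and every
$x\in S(\kappa)$, the map $H^{i,j}(\kappa)\to H^{i,j}(J_x)$ is bijective for all
$i$ and all $j<m$. Then $p$ is $m$-acyclic.
\end{lm}

\begin{proof}
Filter $Y$ by codimension of supports, and $Y\times_SJ$ by the inverse images of
these supports. By purity and continuity, the map on $E_1$-terms of the two
spectral sequences is the sum, over the points $y\in Y$, of the maps
$H^{*,j-c}(\kappa(y))\to H^{*,j-c}(J_y)$, where $c$ is the codimension of $y$.
These are bijective for $j<m$.
\end{proof}

\begin{num}
For a $\mu_2$-torsor $o$, given by $\rho:S'\to S$, let $\chi_o$ be the
anti-invariant summand of $\rho_*\Lambda=\rho_\sharp\Lambda$. We have
$\chi_o\otimes\chi_{o'}\simeq\chi_{o\cdot o'}$, and in particular
$\chi_o\otimes\chi_o\simeq\Lambda$. For a quadratic bundle $(V,q)$, we write
$\chi_q$ for the object attached to the torsor of square roots of $\det q$.

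Suppose that $V$ has rank $d+2\geq2$. Let $\pi:Q\to S$ be the quadric bundle
$\{q=0\}\subset\PP(V)$. The powers $1,h,\dots,h^d$ of the hyperplane class define a
map
$$
\alpha_Q:\bigoplus_{i=0}^d\Lambda(-i)[-2i]\to\pi_*\Lambda.
$$
The next lemma is the motivic form of a computation of Edidin and Graham
\cite{EG95}.
\end{num}

\begin{lm}\label{lm:quadric}
If $d$ is odd, $\alpha_Q$ is an isomorphism. If $d=2e$ and $S$ is smooth, the cone
of $\alpha_Q$ is isomorphic to $\chi_q(-e)[-2e]$.
\end{lm}

\begin{proof}
A quadratic form over a field splits over an extension whose degree is a power of
$2$. By proper base change and (M3), it is therefore enough to check isomorphisms
on split quadrics over fields. The motive of such a quadric is a sum of Tate
motives, indexed by a basis of its Chow groups. For $2i\neq d$, the group
$\mathrm{CH}^i\otimes\Lambda$ is free on $h^i$. This settles the odd case. If
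$d=2e$, the group $\mathrm{CH}^e$ is free on the classes $l,l'$ of the two rulings,
and $h^e=l+l'$.

In the even case, let $G\to S$ be the scheme of maximal isotropic subspaces and
$G\to S'\xrightarrow{\rho}S$ its Stein factorization. As $-1$ is a square in $k$,
the cover $\rho$ is the torsor of square roots of $\det q$. At each generic point
of $S'$, choose a splitting field of degree $2^b$ and a linear subspace over it in
the tautological ruling. Push its class forward, divide by $2^b$ and take closures.
This gives $\gamma\in\mathrm{CH}^e(Q\times_SS')\otimes\Lambda$.

On a geometric fibre, $\gamma$ is determined by its intersection numbers with $h^e$
and with a maximal linear subspace. These numbers are locally constant on $G$.
Hence $\gamma$ is the class of the tautological ruling on every geometric fibre.
Now $\gamma$ defines a map $\rho_\sharp\Lambda(-e)[-2e]\to\pi_*\Lambda$, and so a
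map from $\chi_q(-e)[-2e]$ to the cone of $\alpha_Q$. On a split fibre this is an
isomorphism, since $l-l'$ generates $(\Lambda l\oplus\Lambda l')/(l+l')$.
\end{proof}

\begin{num}
Let $f$ be a function on a scheme $U$, let $i:U_0\to U$ be its zero locus and $j$
the complementary open immersion. Let $\Psi_f$ be Ayoub's nearby cycles functor
(\cite[Sect.~3.5]{Ayo07}). It is built from direct and inverse images and homotopy
colimits, so it is an exact functor of stable $\infty$-categories. We define
$\Phi_f:\DM(U)\to\DM(U_0)$ as the fibre of the natural map $i^*\to\Psi_fj^*$. By
\emph{loc.\ cit.}:
\begin{itemize}
\item[(V1)] $\Phi$ commutes with smooth pullbacks, projective direct images and
Tate twists;
\item[(V2)] $\Phi$ preserves constructible objects;
\item[(V3)] $\Phi_f(\Lambda)$ vanishes on the open set where $f$ is smooth.
\end{itemize}
The following is the motivic stabilization isomorphism. Compare
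\cite[Sect.~5]{BBDJS15} for perverse sheaves, and the appendix of \cite{HPL22} for
the motivic vanishing cycles of a quadratic form.
\end{num}

\begin{prop}\label{prop:stab}
Let $f$ be a function on a smooth scheme $U$. Let $(V,q)$ be a quadratic bundle of
rank $2e$ on $U$, with zero section $z$. Then
$$
\Phi_{f+q}(\Lambda)\simeq z_*\big(\Phi_f(\Lambda)\otimes\chi_q\big)(-e)[-2e].
$$
\end{prop}

\begin{proof}
We may assume $e\geq1$. Let $t$ be the coordinate on $\AA^1$, and consider
$$
\bar V=\{(u,t,[v:w])\mid q(v)=(t-f(u))w^2\}\subset\AA^1\times\PP(V\oplus\cO),
$$
with its projection $\pi:\bar V\to U\times\AA^1$. The open set $w\neq0$ is $V$, and
$t=f+q$ on it. The map $\pi$, hence also the function $t$, is smooth outside the
zero section of $V$. By (V1) and (V3), $\Phi_t(\Lambda_{\bar V})$ is supported on
$z(U_0)$, where it agrees with $\Phi_{f+q}(\Lambda)$. Note that $\pi z$ is the
graph $\delta:U\to U\times\AA^1$ of $f$.

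Let $C$ be the cone of the map
$\bigoplus_{i=0}^{2e-1}\Lambda(-i)[-2i]\to\pi_*\Lambda$ given by the powers of the
hyperplane class. Outside $\delta(U)$, the map $\pi$ is a smooth quadric bundle of
odd dimension. So $C=\delta_*\delta^*C$ by Lemma~\ref{lm:quadric}.

Over $\delta(U)$ we find the projective cone $\hat Q$ on
$Q=\{q=0\}\subset\PP(V)$. The complement of the vertex is a line bundle over $Q$,
whose zero section is the hyperplane section $w=0$. Therefore the unit and the
Gysin map of this section give an isomorphism
$$
\Lambda\oplus\pi_{Q*}\Lambda(-1)[-2]\simeq\pi_{\hat Q*}\Lambda,
$$
under which $h^{i-1}$ on $Q$ goes to $h^i$ on $\hat Q$. Thus $\delta^*C$ is the cone
of $\alpha_Q$ twisted by $(-1)[-2]$. By Lemma~\ref{lm:quadric}, it is
$\chi_q(-e)[-2e]$.

Since $t$ is smooth on $U\times\AA^1$, the functor $\Phi_t$ kills the objects
$\Lambda(-i)$. By (V1) we obtain
$$
\pi_*\Phi_t(\Lambda_{\bar V})\simeq\Phi_t(C)\simeq\delta_*\Phi_f(\chi_q)(-e)[-2e].
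$$
Finally $\Phi_f(\chi_q)\simeq\Phi_f(\Lambda)\otimes\chi_q$, by (V1) applied to the
double cover defining $\chi_q$.
\end{proof}

\section{Acyclic critical charts}

\begin{num}
We recall Joyce's definition. Let $S$ be a closed subscheme, with ideal $I$, of a
smooth scheme $U$. Consider the sheaf of classes $f\in\cO_U/I^2$ such that
$df\in I\Omega_U$ and $f$ vanishes on $S_{\mathrm{red}}$. It does not depend on the
embedding. It is contravariant in $S$, and pullback is computed by any extension of
the morphism to the ambient schemes (\cite[Th.~2.1, Prop.~2.3]{Joy15}). A
\emph{d-critical structure} is a section $s$ of this sheaf such that, Zariski
locally, $S=\Crit(f)$ for some embedding and some representative $f$ of $s$. One
has:
\begin{itemize}
\item[(D1)] (\cite[Prop.~2.7]{Joy15}) If $x\in S$ is a closed point and
$\dim U=\dim T_xS$, then $S=\Crit(f)$ near $x$ for \emph{every} representative $f$
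of $s$.
\item[(D2)] (\cite[Prop.~2.8]{Joy15}) The pullback of a d-critical structure along a
smooth morphism is a d-critical structure.
\end{itemize}
A d-critical structure on a stack $X$ is a compatible family of such structures on
the smooth $X$-schemes. It defines a canonical line bundle $K_X$ on
$X_{\mathrm{red}}$, and an \emph{orientation} is a square root $K_X^{1/2}$. From
now on, $X$ is an oriented d-critical stack.
\end{num}

\begin{df}
A \emph{chart} of $X$ is a triple $\fc=(U,f,p)$, where $U$ is a smooth
equidimensional affine scheme, $f$ is a function on $U$, and
$p:R=\Crit(f)\to X$ is a smooth morphism of constant relative dimension. We require
that $f$ represent the d-critical structure induced on $R$, and that the integer
$n(\fc)=\dim U-\dim p$ be even.
\end{df}

The parity can always be adjusted by adding the square of a new variable. So every
smooth $X$-scheme has a Zariski cover by critical loci of charts.

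\begin{num}\label{num:charts}
For a chart $\fc$ there is a canonical isomorphism on $R_{\mathrm{red}}$
$$
\iota_\fc:p^*K_X\to(K_U\otimes K_{R/X}^{-1})^{\otimes2}.
$$
At a closed point $x$, the source is identified with
$(\det T_x^*R\otimes K_{R/X,x}^{-1})^{\otimes2}$, independently of $(U,f)$ and
compatibly with smooth morphisms. The map $\iota_\fc$ is then given by the
determinant of the Hessian of $f$ on $T_xU/T_xR$ (\cite[Th.~2.28,
Prop.~2.30]{Joy15}, \cite[Th.~3.15]{BBBJ15}). Let $o(\fc)$ be the $\mu_2$-torsor on
$R$ of isomorphisms $p^*K_X^{1/2}\to K_U\otimes K_{R/X}^{-1}$ with square
$\iota_\fc$. With $n=n(\fc)$, we define a constructible object of $\DM(R)$:
$$
\varphi_\fc=\Phi_f(\Lambda)|_R\otimes\chi_{o(\fc)}\,(n/2)[n].
$$
There are two operations on charts.

\emph{Pullback.} Let $g:U'\to U$ be smooth of constant relative dimension, with $U'$
affine. Then $\Crit(fg)=g^{-1}(R)$, and $g^*\fc=(U',fg,pg)$ is a chart with the same
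integer $n$. The Hessians correspond under $g$, so $o(g^*\fc)\simeq g^*o(\fc)$. By
(V1),
\begin{equation}\label{eq:pullback}
\varphi_{g^*\fc}\simeq g^*\varphi_\fc.
\end{equation}
If $g$ is \'etale and $g^{-1}(R)\to R$ is an isomorphism, we call $U'$ a
\emph{neighbourhood} of $R$.

\emph{Stabilization.} Let $(V,q)$ be a quadratic bundle of even rank on $U$. Then
$\fc\oplus q=(V,f+q,p)$ is a chart with critical locus $R$. Its torsor differs from
$o(\fc)$ by the torsor of square roots of $\det q$. By Proposition~\ref{prop:stab},
\begin{equation}\label{eq:stab}
\varphi_{\fc\oplus q}\simeq\varphi_\fc.
\end{equation}
\end{num}

Joyce proved that two charts are locally related by these operations. We need this
without localizing on $R$.

\begin{prop}\label{prop:compare}
Let $\fc=(U,f,p)$ and $\fc'=(U',f',p)$ be charts with the same critical locus
$p:R\to X$. After passing to neighbourhoods of $R$ and stabilizing, they become
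isomorphic by a map which is the identity on $R$. In particular
$\varphi_\fc\simeq\varphi_{\fc'}$.
\end{prop}

\begin{proof}
We use twice the following lifting property (\cite[Tag 07M7]{Stacks}). A morphism
from a closed subscheme of an affine scheme to a smooth affine scheme extends to an
affine \'etale neighbourhood of that subscheme. Let $I$ be the ideal of $R$ in $U$.

After replacing $U$ by a neighbourhood, the inclusion $R\to U'$ extends to
$a:U\to U'$. Since $f$ and $f'$ represent the same d-critical structure,
$f-f'a\in I^2$. Write $f-f'a=\sum_{i=1}^ly_iz_i$, where the $y_i$ generate $I$ and
$z_i\in I$. Replace $\fc'$ by its stabilization by the hyperbolic form on
$\AA^{2l}$, and $a$ by $(a,y,z)$. Now $f=f'a$. A tangent vector at a point of $R$
which is killed by all $dy_i$ is tangent to $R$, so $da$ is injective along $R$.
Shrinking $U$, we may assume that $T_U$ is a subbundle of $a^*T_{U'}$. Let $V$ be the
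quotient. Its rank $n(\fc')-n(\fc)$ is even.

The form $df'$ gives a linear map $\lambda:a^*T_{U'}\to\cO_U$. Its image lies in
$I$, because $a$ sends $R$ to $\Crit(f')$. Its restriction to $T_U$ is $df$, whose
image is all of $I$. So $\ker\lambda$ surjects onto $V$, and as $U$ is affine there
is a splitting $\sigma:V\to\ker\lambda$.

The pair $(a,\sigma)$ is a morphism to $U'$ from the first infinitesimal
neighbourhood of the zero section of $V$. Extend it to $\tau:V_1\to U'$, where $V_1$
is an affine \'etale neighbourhood of the zero section. The map $\tau$ is \'etale
along $U$. Since $\lambda\sigma=0$, the function $f'\tau-f$ vanishes to second order
along $U$. Hence
$$
f'\tau=f+\beta(v,v),
$$
where $v$ is the tautological section and $\beta$ is a symmetric bilinear form on
the pullback of $V$ to $V_1$. Put $q=\beta|_U$. At a closed point $x\in R$, the
Hessian of $f'\tau$ is $\Hess(f)\oplus2q$. Both this Hessian and $\Hess(f)$ have
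kernel $T_xR$. So $q$ is nondegenerate along $R$, and on all of $U$ after
shrinking.

Write $\beta(v,v')=q(Av,v')$, where $A$ is self-adjoint for $q$ and $A|_U=1$.
Squaring is \'etale at $1$ on the scheme of self-adjoint endomorphisms. After
refining $V_1$, we therefore have $A=A_1^2$ with $A_1$ self-adjoint and
$A_1|_U=1$. The $U$-morphism $V_1\to V$ given by $A_1v$ is \'etale along $U$, and it
pulls $f+q$ back to $f'\tau$. A suitable affine open subset of $V_1$ containing $R$
is thus a neighbourhood of $R$ both in $\fc\oplus q$ and in $\fc'$. The last claim
follows from \eqref{eq:pullback} and \eqref{eq:stab}.
\end{proof}

\begin{cor}\label{cor:overlap}
Let $\fc$ and $\fc'$ be any two charts, with critical loci $R$ and $R'$. On
$R\times_XR'$ there is an isomorphism
$\mathrm{pr}_1^*\varphi_\fc\simeq\mathrm{pr}_2^*\varphi_{\fc'}$.
\end{cor}

\begin{proof}
The scheme $R\times_XR'$ is affine, and smooth over $R$ and over $R'$. A smooth
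algebra over a quotient of a ring lifts to a smooth algebra over that ring
(\cite[Tag 07M8]{Stacks}). So $R\times_XR'$ is the critical locus of a pullback of
$\fc$, and also of a pullback of $\fc'$. Apply \eqref{eq:pullback} and
Proposition~\ref{prop:compare}.
\end{proof}

\begin{num}\label{num:Sigma}
We turn to the construction of acyclic charts. Fix $m\geq1$. Let $L$ be the
tautological bundle on the Grassmannian $\Gr$ of $2m$-planes in $k^{4m}$. Let
$B\to\Gr$ be the $\Sp_{4m}$-torsor of symplectic bases of $L\oplus L^\vee$, equipped
with its standard alternating form. For $\nu\geq0$, let $\Sigma_\nu^\flat\to\Gr$ be
the scheme of nondegenerate quadratic forms on $\cO^\nu\oplus L$, and put
$$
\Sigma_\nu=\Sigma_\nu^\flat\times_{\Gr}B.
$$
It is important that the range in the next lemma does not depend on $\nu$.
\end{num}

\begin{lm}\label{lm:SpO}
For every finitely generated extension $\kappa$ of $k$ and every $\nu\geq0$, the map
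$H^{i,j}(\kappa)\to H^{i,j}(\Sigma_{\nu,\kappa})$ is bijective for all $i$ and all
$j<m$.
\end{lm}

\begin{proof}
We work over $\kappa$, where Lemma~\ref{lm:fibres} and the odd case of
Lemma~\ref{lm:quadric} hold with the same proofs. Put $H=H^{**}(\kappa)$ and
$r=2m+\nu$. The motivic cohomology of a classifying stack is defined by
approximation, as in \cite{Tot99} and \cite{EG98}. An $m$-acyclic morphism between
smooth stacks induces an isomorphism on it in weights less than $m$.

We first recall why, in weights less than $m$,
\begin{equation}\label{eq:BO}
H^{**}(\BO_r)=H[c_2,c_4,\dots].
\end{equation}
The odd Chern classes of the tautological bundle vanish, as it is self-dual and $2$
is invertible. Suppose $r=2\ell+1$. The stabilizer of a complete isotropic flag is an
extension of $\GG^\ell\times\mu_2$ by a unipotent group. So the bundle of such flags
over $\BO_r$ has cohomology $H[t_1,\dots,t_\ell]$, and $c_{2i}$ maps, up to sign, to
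the $i$-th elementary symmetric function of the $t_j^2$. This flag bundle is a tower
of quadric bundles of dimensions $2\ell-1,\dots,3,1$. By Lemma~\ref{lm:quadric}, its
cohomology is free over $H^{**}(\BO_r)$ on the monomials $\prod t_j^{e_j}$ with
$0\leq e_j\leq2(\ell-j)+1$. The same monomials form a basis over the subring
$H[c_2,\dots,c_{2\ell}]$. Hence the two rings are equal.

If $r$ is even, $\BO_r\to\BO_{r+1}$ is the bundle of affine quadrics $\{q=1\}$. Over
an extension whose degree is a power of $2$, each fibre becomes the split affine
quadric, whose motive is $\Lambda\oplus\Lambda(r/2)[r]$. As $r/2\geq m$, this map is
$m$-acyclic by (M3) and Lemma~\ref{lm:fibres}. This proves \eqref{eq:BO}.

Next consider the map $\Sigma_\nu^\flat\to\BO_r$ which classifies the quadratic
bundle $\cV=\cO^\nu\oplus L$. A point of its fibre over a quadratic space $V$
consists of an injection $\kappa^\nu\to V$, a retraction of it, and an injection
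$V/\kappa^\nu\to\kappa^{4m}$. The retractions form a torsor under a vector bundle.
Each of the other two choices is made in a vector bundle, outside a closed subset of
codimension at least $2m+1$. So this map is $m$-acyclic.

Put $b_i=c_{2i}(L\oplus L^\vee)$. On $\Sigma_\nu^\flat$ we have
$c(L\oplus L^\vee)=c(\cV)^2$. Thus $b_i$ is the sum of $2c_{2i}(\cV)$ and a polynomial
in lower classes. It follows that, in weights less than $m$,
$$
H^{**}(\Sigma_\nu^\flat)=H[b_1,\dots,b_{2m}].
$$

Finally, choosing a symplectic basis one hyperbolic pair at a time gives a tower
$$
\Sigma_\nu=E_0\to E_1\to\dots\to E_{2m}=\Sigma_\nu^\flat.
$$
On $E_i$, the orthogonal complement of the pairs already chosen is a bundle of rank
$2i$ with top Chern class $b_i$. The scheme $E_{i-1}$ is a torsor under a vector
bundle over the complement of its zero section. We get exact sequences
$$
\cdots\to H^{*-4i,j-2i}(E_i)\xrightarrow{b_i}H^{*,j}(E_i)\to H^{*,j}(E_{i-1})\to\cdots
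$$
By descending induction on $i$, we have $H^{**}(E_i)=H[b_1,\dots,b_i]$ in weights
less than $m$. The case $i=0$ is the lemma.
\end{proof}

The following global Darboux theorem does not use the orientation.

\begin{thm}\label{thm:darboux}
For every $m\geq1$, there is a chart $(U,f,p)$ of $X$ such that $p$ is $m$-acyclic.
\end{thm}

\begin{proof}
Write $X=[Z/\GL_N]$, and let $M$ be the scheme of injective linear maps
$k^N\to k^{N+m}$. The quotient $(Z\times M)/\GL_N$ is quasi-affine over a
Grassmannian, so it is a quasi-projective scheme. Its map to $X$ is $m$-acyclic. By
Jouanolou's trick (\cite{Jou73}), a quasi-projective scheme carries a torsor under a
vector bundle whose total space is affine. We thus obtain an $m$-acyclic morphism
$S\to X$ of constant relative dimension with $S$ affine.

Embed $S$ in an affine space $E$, with ideal $I=(g_1,\dots,g_l)$. As $E$ is affine,
the d-critical structure of $S$ is represented by a polynomial $f_0$. With the
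notation of \ref{num:Sigma}, let $P\to B$ be the vector bundle of all quadratic forms
on $\cO^l\oplus L$. On the smooth scheme $\cU=E\times(P\times_BL)$, consider the
function
$$
F(u,a,v)=f_0(u)+a\big(g_1(u),\dots,g_l(u),v\big).
$$
Let $J=(g_1,\dots,g_l,v)$ be the ideal of $S\times P$ in $\cU$. Then
$F\equiv f_0$ modulo $J^2$. So $F$ represents the d-critical structure which
$S\times P$ has by (D2), and $S\times P\subset\Crit(F)$. Let $\cU'\subset\cU$ be the
largest open set on which these two closed subschemes are equal, and put
$$
W=(S\times P)\cap\cU'=\Crit(F|_{\cU'}).
$$

We claim that a point $w$ of $S\times P$ lies in $W$ if and only if the Hessian of
$F$ is nondegenerate on $T_w\cU/T_w(S\times P)$. Both conditions are constructible, so
we may assume that $w$ is closed. The kernel of the Hessian is $T_w\Crit(F)$, which
gives one implication. Conversely, suppose that $T_w\Crit(F)=T_w(S\times P)$. Near $w$,
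choose a smooth subscheme $\cU_1\subset\cU$ which contains $\Crit(F)$ and has this
tangent space. By (D1), we have $\Crit(F|_{\cU_1})=S\times P$ near $w$. Since
$\Crit(F)\subset\Crit(F|_{\cU_1})$, the claim follows.

Now let $x\in S(\kappa)$. Put $N_x=T_xE/T_xS$ and $\nu=\dim N_x$. The differential of
$g=(g_1,\dots,g_l)$ embeds $N_x$ in $\kappa^l$. Half the Hessian of $f_0$ induces a
quadratic form $h_x$ on $N_x$. By the claim, the fibre $W_x$ is the scheme of
$a\in P_\kappa$ such that the form
$$
h_x+a|_{N_x\oplus L}
$$
is nondegenerate. Sending $a$ to this form makes $W_x$ a torsor under a vector bundle
over $\Sigma_{\nu,\kappa}$. By Lemmas~\ref{lm:SpO} and~\ref{lm:fibres}, the smooth
morphism $W\to S$ is $m$-acyclic.

Apply Jouanolou's trick to $\cU'$ to get $U\to\cU'$ with $U$ affine, and let $f$ be
the pullback of $F$. Then $\Crit(f)$ is a torsor under a vector bundle over $W$. So
$p:\Crit(f)\to W\to S\to X$ is $m$-acyclic. It remains to add a square if the parity
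requires it.
\end{proof}

\section{The Donaldson--Thomas motive}

\begin{num}
As usual, $\DM(X)$ is the limit of the $\infty$-categories $\DM(S)$ over the affine
schemes $S$ smooth over $X$, the transition functors being pullbacks along all
$X$-morphisms. When $X$ is a scheme this gives back the previous category. We write
$N_S$ for the component of an object $N$, and call $N$ constructible if all $N_S$ are.
For $p:R\to X$ smooth with $R$ affine, the functor $p_\sharp:\DM(R)\to\DM(X)$ is
computed on each $S$ by base change, and satisfies the projection formula.
\end{num}

We first bound the weights of all the $\varphi_\fc$ at once.

\begin{lm}\label{lm:uniform}
There are integers $m\geq1$ and $a\geq0$ such that, for every chart $\fc$ with
critical locus $R$,
$$
\varphi_\fc\in\DM_{<m}(R)\qquad\text{and}\qquad
\varphi_\fc\otimes\DM_{\geq m+a}(R)\subset\DM_{\geq m}(R).
$$
\end{lm}

\begin{proof}
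Write $X=[Z/\GL_N]$ and cover $Z$ by the critical loci of finitely many charts. After
adding squares to equalize dimensions, their disjoint union is a chart $\fc_0$, with
critical locus $R_0$. Choose $m$ and $a$ for $\varphi_{\fc_0}$ as in
Lemma~\ref{lm:weights}(2).

Let $\fc$ be any chart. As $\GL_N$-torsors are Zariski locally trivial,
$\mathrm{pr}_1:R\times_XR_0\to R$ has sections Zariski locally. Both claims are local,
so we may assume that there is a section $\sigma$. By Corollary~\ref{cor:overlap},
$\varphi_\fc\simeq(\mathrm{pr}_2\sigma)^*\varphi_{\fc_0}$, which gives the second
claim. The same corollary shows that $\mathrm{pr}_1^*\varphi_\fc$ lies in $\DM_{<m}$,
because $\mathrm{pr}_2$ is smooth. For $C\in\DM_{\geq m}(R)$, the complex
$\RHom(C,\varphi_\fc)$ is a retract of
$\RHom(\mathrm{pr}_1^*C,\mathrm{pr}_1^*\varphi_\fc)=0$. This gives the first claim.
\end{proof}

\begin{thm}\label{thm:main}
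Let $X$ be an oriented d-critical stack of finite type over $k$, with affine
stabilizers and the resolution property. There is a constructible object
$\varphi_X\in\DM(X)$ such that
\begin{equation}\label{eq:main}
p^*\varphi_X\simeq\varphi_\fc\qquad\text{for every chart }\fc=(U,f,p).
\end{equation}
It is unique up to isomorphism.
\end{thm}

\begin{proof}
Take $m$ and $a$ as in Lemma~\ref{lm:uniform}. By Theorem~\ref{thm:darboux}, there is a
chart $\fc$ whose map $p:R\to X$ is $(m+a)$-acyclic. Put
$$
M=p_\sharp\varphi_\fc\in\DM(X).
$$

By a \emph{truncation} of $N\in\DM(S)$ we mean a morphism $N\to N'$ with
$N'\in\DM_{<m}(S)$ and with fibre in $\DM_{\geq m}(S)$. By orthogonality, a truncation
is initial among the morphisms from $N$ to objects of $\DM_{<m}(S)$. So the space of
truncations of $N$ is empty or contractible. By Lemma~\ref{lm:weights}(1), truncations
are stable under smooth pullback, and being a truncation is a Zariski local property.
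By descent, the existence of a truncation is therefore Zariski local as well.

Let $\fc'$ be a chart with critical locus $S$, and let $p_S:R\times_XS\to S$ be the
projection. Corollary~\ref{cor:overlap} and the projection formula give
$$
M_S\simeq p_{S\sharp}\,p_S^*\varphi_{\fc'}\simeq\varphi_{\fc'}\otimes p_{S\sharp}\Lambda.
$$
The fibre of $p_{S\sharp}\Lambda\to\Lambda$ lies in $\DM_{\geq m+a}(S)$. By
Lemma~\ref{lm:uniform}, the resulting map
\begin{equation}\label{eq:trunc}
M_S\to\varphi_{\fc'}
\end{equation}
is a truncation. An arbitrary affine $S$ smooth over $X$ is covered by critical loci
of charts. So $M_S$ always has a truncation, and its target is constructible.

These truncations are stable under pullback along any $X$-morphism $u:S'\to S$,
smooth or not. Indeed, the truncations of $M_{S'}$ and $M_S$ pull back, along the two
smooth projections, to truncations of $M_{S'\times_XS}$. These are isomorphic.
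Pulling back further along the graph of $u$ gives the assertion.

The spaces of truncations of the $M_S$ thus form a diagram of contractible spaces,
whose limit is contractible. A point of this limit is a morphism $M\to\varphi_X$ in
$\DM(X)$ which is a truncation on every $S$. The object $\varphi_X$ is constructible,
and it satisfies \eqref{eq:main} by \eqref{eq:trunc}.

Suppose that $\varphi'$ also satisfies \eqref{eq:main}. Then
$M\simeq p_\sharp p^*\varphi'\simeq\varphi'\otimes p_\sharp\Lambda$. By
Lemma~\ref{lm:uniform}, the counit $M\to\varphi'$ is a truncation on every chart, hence
on every $S$. It is another point of the same contractible space, and so
$\varphi'\simeq\varphi_X$.
\end{proof}

By uniqueness, the formation of $\varphi_X$ commutes, up to isomorphism, with
restriction to open substacks.

\begin{cor}\label{cor:betti}
If $k=\CC$, the rational Betti realization of $\varphi_X$ is isomorphic to the
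Donaldson--Thomas perverse sheaf $P_X$.
\end{cor}

\begin{proof}
Choose a chart $\fc=(U,f,p)$ such that $p$ is $1$-acyclic, and let $d=\dim p$. Looking
at $H^{0,0}$, we see that $p$ is surjective with geometrically connected fibres. By
\cite[Th.~6.9]{BBDJS15} and \cite[Th.~1.3]{BBBJ15}, $p^*P_X[d]$ is the perverse sheaf of
vanishing cycles of $f$, twisted by $o(\fc)$. Betti realization commutes with nearby
cycles on constructible objects (\cite[Th.~4.9]{Ayo10}). So this twisted perverse sheaf
is the realization of $\varphi_\fc[d]\simeq p^*\varphi_X[d]$.

The functor $p^*[d]$ is conservative and exact for the perverse $t$-structure. Hence
the realization of $\varphi_X$ is perverse. Since the fibres of $p$ are connected,
$p^*[d]$ is fully faithful on perverse sheaves (\cite[Prop.~4.2.5]{BBD82} and smooth
descent), and the isomorphism descends to $X$.
\end{proof}

Moduli of coherent sheaves on a smooth projective Calabi--Yau threefold over $\CC$
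are d-critical (\cite{PTVV13}, \cite{BBBJ15}). Orientations of the stack of all
coherent sheaves are constructed in \cite{JU21}.

\begin{cor}\label{cor:CY}
Let $Y$ be a smooth projective Calabi--Yau threefold over $\CC$.
\begin{enumerate}
\item For every orientation of the stack $\mathfrak M$ of all coherent sheaves on $Y$,
there is a constructible object of $\DM(\mathfrak M)$ satisfying \eqref{eq:main}.
\item Let $\pi:X\to\spec\CC$ be an oriented projective moduli scheme of stable sheaves
on $Y$. Then $\pi_*\varphi_X$ is a geometric motive with coefficients in $\ZZ[1/2]$.
Its rational Betti realization is $R\Gamma(X,P_X)$, whose Euler characteristic is the
Donaldson--Thomas invariant of $X$. There are cycle class maps
$$
\Hom_{\DM(X)}(\Lambda,\varphi_X(j)[i])\to H^i(X,P_X).
$$
\end{enumerate}
\end{cor}

\begin{proof}
The $r$-regular sheaves with a given Hilbert polynomial form an open substack of
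$\mathfrak M$, which is the quotient of an open subset of a Quot scheme by a general
linear group. So $\mathfrak M$ is the union of an increasing sequence of open
substacks $X_i$ to which Theorem~\ref{thm:main} applies. An object of
$\DM(\mathfrak M)=\lim_i\DM(X_i)$ is a sequence of objects with isomorphisms between
consecutive restrictions, and such isomorphisms exist for the $\varphi_{X_i}$. Every
chart factors through some $X_i$. This proves (1).

Part (2) follows from Corollary~\ref{cor:betti}, since $\pi_*$ preserves constructible
objects and commutes with realization. The pointwise Euler characteristic of $P_X$ is
Behrend's function (\cite{BBDJS15}), so the Euler characteristic is computed by
\cite{Beh09}.
\end{proof}

\begin{rem}\label{rem:final}
Since $-1$ is a square in $k$, the rationalization of $\DM$ is the rational stable
motivic homotopy category $\SH_\QQ$ (\cite[Sect.~16.2]{CD19}). Thus
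Theorem~\ref{thm:main} also glues vanishing cycles in $\SH_\QQ$.

We inverted $2$ in Lemmas~\ref{lm:quadric} and~\ref{lm:SpO}. With integral
coefficients, the motive of an affine quadric is not determined by the rank and the
discriminant of the form (\cite{BV18}). We therefore expect an integral statement to
require finer orientation data, as happens for matrix factorizations in \cite{HHR25}.

The resolution property was used for the affine diagonal, in the first paragraph of
the proof of Theorem~\ref{thm:darboux}, and in the choice of $\fc_0$ in
Lemma~\ref{lm:uniform}.
\end{rem}

\end{document}
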